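\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\inte}{int}
\numberwithin{equation}{section}

\begin{document}

\title[Homoclinic points at every saddle of the standard map]{Transversal homoclinic points at every saddle of the standard map via finite order contacts and without generic assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every non-zero value of the parameter, every hyperbolic periodic point of the standard map has transversal homoclinic points, and that no invariant circle of this map has rational rotation number. The proof allows periodic points of arbitrary degeneracy and works on a closed surface of any genus $g$. If an analytic area preserving map has isolated periodic points and extends to an automorphism of a complex surface without periodic rational curves, then at most $\max\{0,2g-2\}$ of its saddles lack transversal homoclinic points.
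\end{abstract}

\maketitle

\section{Introduction}

A transversal homoclinic point is the simplest certificate of chaos for a surface diffeomorphism. By the theorem of Birkhoff and Smale (see \cite{Mos73}), a saddle with such a point belongs to an invariant Cantor set on which an iterate of the map is conjugate to a full shift. Poincar\'e expected these points to be abundant in conservative systems, and the problem of deciding whether \emph{every} saddle of an area preserving map has one goes back to him.

For generic maps the answer is affirmative. It is due to Takens \cite{Tak72} in the $C^1$ topology. In the $C^r$ topology it is due to Robinson \cite{Rob73} and Pixton \cite{Pix82} on the sphere, to Oliveira \cite{Oli87} on the torus, and to Le Calvez and Sambarino on all closed orientable surfaces. The last authors prove the following.

\begin{theorem}[\cite{LS22}]\label{thm:LS}
Consider an area preserving diffeomorphism of a closed orientable surface of genus $g$. Assume that all periodic points are elliptic or hyperbolic, that stable and unstable branches which meet also meet transversally, and that each elliptic point is surrounded by arbitrarily small curves made of pieces of the invariant manifolds of a saddle. If there are more than $\max\{0,2g-2\}$ hyperbolic periodic points, then each of them has a transversal homoclinic point.
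\end{theorem}

These hypotheses involve all the periodic orbits at once, so they are out of reach for a map given by a formula. Our aim is to solve the problem for explicit maps, at all values of their parameters. The main example is the \emph{standard map}
\begin{equation}\label{eq:standard}
f_k(x,y)=(x+y+k\sin x,\ y+k\sin x),\qquad (x,y)\in\T^2=(\R/2\pi\Z)^2 .
\end{equation}

The closest earlier work is that of Oliveira and Contreras \cite{OC22}, who extend a theorem of Mather \cite{Mat81}. They need no stability assumption on elliptic points. They do need the fixed points in the closure of the invariant manifolds to be non-degenerate, and the saddles to have no connections. For entire maps, connections between hyperbolic saddles are excluded by Ushiki's Theorem \cite{Ush80}. In this way the principal fixed point of $f_k$ is treated, for all parameters but one, in \cite{OC22,Oli24}. To treat a saddle of period $n$ one would have to control the fixed points of $f_k^{2n}$, and these do degenerate at bifurcations. We know of no value of $k$ for which non-degeneracy has been verified for all periods.

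We follow the strategy of Fontich, Garijo and Jarque \cite{FGJ24}, which in turn builds on Churchill and Rod \cite{CR80}. One looks first for a merely topological crossing. One checks that the invariant curves have analytic parametrizations even where the usual theory does not provide them, so that their contacts have finite order. A local first integral then turns a crossing into transversal ones. In \cite{FGJ24} the usual theory fails along a line where the inverse map is not smooth. Here it fails at the degenerate periodic points.

Throughout the paper $S$ is a closed connected analytic surface of genus $g$ with an analytic area form, and $f$ is an analytic diffeomorphism of $S$ preserving this form. We say that $f$ has \emph{isolated periodic points} if each iterate has finitely many fixed points. Roughly speaking, a fixed point is \emph{turning} if nearby orbits wind around it. It is a \emph{generalized saddle} if it has finitely many analytic stable and unstable \emph{branches}, separated by hyperbolic sectors. Precise definitions are in Section \ref{sec:prelim}. A \emph{connection} is an arc shared by a stable and an unstable branch of generalized saddles of some iterate. Our first result extends Ushiki's Theorem to degenerate points.

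\begin{thmA}
Assume that $f$ has isolated periodic points.
\begin{itemize}
\item[(a)] Every fixed point of an iterate of $f$ is turning or a generalized saddle.
\item[(b)] Suppose that $S$ is a totally real analytic submanifold of a complex surface $X$, and that $f$ extends to a holomorphic automorphism $F$ of $X$ with no periodic rational curve. Then $f$ has no connections.
\end{itemize}
\end{thmA}

Theorem A shows that all contacts have finite order, but it does not produce any. This is done in the next result, which is purely real.

\begin{thmB}
Assume that $f$ has isolated periodic points and no connections.
\begin{itemize}
\item[(a)] With at most $\max\{0,2g-2\}$ exceptions, every hyperbolic periodic point has the following property: each of its two unstable branches meets each of its two stable branches transversally at some point.
\item[(b)] No periodic component of the complement of an invariant continuum has a periodic prime end. In particular, a simple closed curve invariant under an iterate of $f$ contains no periodic point.
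\end{itemize}
\end{thmB}

The bound in (a) is sharp. For $g\ge2$, take a harmonic one-form with $2g-2$ simple zeros and no leaf joining two zeros. The time-one map of the associated area preserving flow satisfies the hypotheses and has no homoclinic points. Part (b) is Mather's generic theorem \cite{Mat81}, here without conditions on the eigenvalues.

On the torus there are no exceptions, and we obtain our main result.

\begin{thmC}
Let $k\ne0$.
\begin{itemize}
\item[(a)] Every hyperbolic periodic point of $f_k$ has transversal homoclinic points, on each of its four pairs of stable and unstable branches. Hence it belongs to a Cantor set on which an iterate of $f_k$ is conjugate to a full shift.
\item[(b)] No simple closed curve invariant under an iterate of $f_k$ contains a periodic point. In particular, all rotational invariant circles have irrational rotation number.
\end{itemize}
The same holds if $k\sin x$ is replaced by any non-constant real trigonometric polynomial.
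\end{thmC}

For the principal fixed point, quantitative transversality results were obtained in \cite{Fon90,Gel99}. Ushiki's Theorem is also used in \cite{CGPT25} to prove positive entropy in explicit families. The real picture near a degenerate fixed point is studied in \cite{DRR81,Sim82}, and invariant curves of parabolic points in \cite{McG73,Hak98}. We give a direct proof of the version we need, because we require complex parametrizations on sectors wider than a half-plane.

Section \ref{sec:prelim} contains the definitions and the known facts that we use. Theorems A, B and C are proved in Sections \ref{sec:A}, \ref{sec:B} and \ref{sec:C}, respectively.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Turning points and generalized saddles}
Let $q$ be a fixed point of $f$. In an analytic chart centred at $q$, we write $D_r$ for the closed disc of radius $r$ and $C_r$ for its boundary. The letter $D$ denotes a small disc of this kind.

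We call $q$ \emph{turning} if, in some chart, the following holds for every small $D$ and every sufficiently small $r$. There is $j\ge1$ such that $f^i(C_r)\subset\inte D$ for $0\le i\le j$, and
\begin{equation}\label{eq:turning}
\Bigl|\sum_{i=0}^{j-1}\Delta(f^i(z))\Bigr|>2\pi
\end{equation}
for every $z\in C_r$ and every continuous determination $\Delta$ of $\arg f(z)-\arg z$ on $D\setminus\{q\}$.

A \emph{stable branch} of $q$ is an injective analytic immersion $L:\R\to S$ such that $f(L(t))=L(t+1)$ and $L(t)\to q$ as $t\to+\infty$. For an \emph{unstable branch} the limit is taken as $t\to-\infty$. We identify a branch with its image and order its points starting from $q$. A \emph{tail} of $L$ is the part that comes after a given point.

We call $q$ a \emph{generalized saddle} if it has $m\ge1$ stable and $m$ unstable branches such that, in some chart and for every small $D$:
\begin{itemize}
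\item[(S1)] The distance to $q$ is strictly monotone along the beginning of each branch, which therefore gives an arc from $q$ to $\partial D$. These \emph{local branches} meet only at $q$, and the stable and unstable ones alternate.
\item[(S2)] A point whose forward (backward) orbit stays in $D$ lies on a stable (unstable) local branch.
\end{itemize}
The components of the complement of the local branches in $D$ are the \emph{sectors}. Each has a stable \emph{side} and an unstable one. Distinct branches of the same type are disjoint.

\begin{lemma}\label{lem:passage}
Let $\Sigma$ be a sector of $q$, with sides $B^s$ and $B^u$. For $z\in\Sigma$, the maximal orbit segment through $z$ contained in $D$, called its \emph{passage}, is finite and lies in $\Sigma$. As $z\to q$, the passages accumulate only on $B^s\cup B^u$, their first points only on $B^s\setminus\{q\}$, and their last points only on $B^u\setminus\{q\}$.

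In particular, a closed invariant set that meets $\Sigma$ arbitrarily near $q$ meets both $B^s\setminus\{q\}$ and $B^u\setminus\{q\}$.
\end{lemma}

\begin{proof}
The maps $f^{\pm1}$ preserve the orientation and each branch, so they send $\Sigma$ into the corresponding sector of a larger disc. Together with (S2), this gives the first assertion. As $z\to q$ the length of the passage tends to infinity. Hence every accumulation point lies in $\overline\Sigma$ and has a half-orbit in $D$, and (S2) applies. For a limit of first points this half-orbit is the forward one, and the limit is not $q$ because its preimage is not in $\inte D$. Last points are treated in the same way.
\end{proof}

If there are no connections, analyticity implies that a compact arc of a stable branch and a compact arc of an unstable one meet in finitely many points, with contacts of finite order. We say that the branches \emph{cross} at such a point if one passes from one side of the other to the opposite side.

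\subsection*{Moser's normal form}
Let $p$ be a hyperbolic fixed point with positive eigenvalues. By \cite{Mos56}, there are analytic coordinates centred at $p$ in which
\begin{equation}\label{eq:moser}
f(\xi,\eta)=\bigl(\lambda(\xi\eta)\,\xi,\ \eta/\lambda(\xi\eta)\bigr),\qquad \lambda(0)>1 .
\end{equation}
Thus $p$ is a generalized saddle with $m=2$, and $\xi\eta$ is a local first integral. Changing signs, we may take any given sector to be the first quadrant.

\subsection*{Prime ends}
A \emph{continuum} is a compact connected set with more than one point. Let $K\subset S$ be a continuum and $U$ a component of $S\setminus K$. A \emph{crosscut} is an open arc in $U$ with endpoints in $K$. We use the following facts from \cite{Mat81,Mat82}; see also \cite[Section 2]{OC22}.
\begin{itemize}
\item[(P1)] $U$ has finitely many ends, each with an annular neighbourhood. Adding a circle of prime ends to each of them gives a compact surface with boundary $\wh U$. If $K$ and $U$ are invariant, then $f$ extends to a homeomorphism $\wh f$ of $\wh U$.
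\item[(P2)] Every prime end $e$ has a basis of neighbourhoods whose traces on $U$ are cut off by crosscuts converging to a point of $K$. The points that arise in this way, called \emph{principal points} of $e$, form a connected set.
\item[(P3)] Suppose that $e$ has only one principal point $q$. Then there is a simple arc $\Gamma:[0,\infty)\to U$ that tends to $q$ in $S$ and to $e$ in $\wh U$. Moreover, the crosscuts in (P2) can be chosen to be components $\beta_r$ of $U\cap C_r$, for a sequence of radii $r\to0$.
\end{itemize}
If $K$ is invariant, then all components of $S\setminus K$ are periodic, because they are permuted by $f$ and the total area is finite.

\section{Proof of Theorem A}\label{sec:A}

Replacing $f$ by an iterate, we consider a fixed point $q$. Suppose that $Df(q)$ has no positive eigenvalue. Then, near $q$, one determination $\Delta$ takes values in $[\delta,2\pi-\delta]$ for some $\delta>0$. So all determinations have constant sign and modulus at least $\delta$, and \eqref{eq:turning} holds with any fixed $j>2\pi/\delta$. Thus $q$ is turning. The case of positive eigenvalues different from $1$ is covered by \eqref{eq:moser}. It remains to study the case in which $Df(q)$ is unipotent, and we do so in four lemmas.

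Take analytic Darboux coordinates $z=(x,y)$ centred at $q$. The formal logarithm of $f$ is a formal Hamiltonian vector field with nilpotent linear part. After a linear symplectic change, this linear part has norm at most $1/10$. Since $q$ is isolated, \L ojasiewicz's inequality gives an integer $N$ such that $|f(z)-z|\ge c|z|^N$ for small real $z$. We put
\[
\nu=N(N+1),\qquad A=9N(\nu+1),\qquad M=3N(A+1)+3 .
\]
Let $H$ be the Taylor polynomial of degree $M$ of the formal Hamiltonian, with $H(0)=0$, and let $\phi^t$ be the flow of $X_H=(H_y,-H_x)$. Since $|\phi^1(z)-z|\le 2|\nabla H(z)|$, near the origin we have
\begin{equation}\label{eq:approx}
f^{\pm1}(z)=\phi^{\pm1}(z)+O(|z|^M),\qquad |\nabla H(z)|\ge c|z|^N,\qquad |f(z)-z|\le |z|/8 .
\end{equation}
The first estimate also holds for complex $z$. Here and below, $c$ and $C$ are positive constants.

The second estimate shows that $\nabla H$ is almost constant on the disc of centre $z$ and radius $c|z|^N$, for small $c$. This has two consequences.
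\begin{itemize}
\item[(L1)] In that disc, each level set of $H$ is contained in a single almost straight arc of the same level.
\item[(L2)] If $|H(z)-h|\le c|z|^{2N}$, then $z$ is within $C|H(z)-h|\,|z|^{-N}$ of $\{H=h\}$.
\end{itemize}

The first lemma says that orbits follow level curves for a long time.

\begin{lemma}\label{lem:follow}
Let $1\le\kappa\le A+1$ and let $R>0$ be small. Assume that $|H(z)|\ge R^\kappa$, that $n\le R^{-\kappa N-1}$, and that $z_i=f^i(z)\in D_R$ for $0\le i\le n$. Then $|H(z_i)-H(z)|\le|H(z)|/2$, and there are times $0=t_0<\dots<t_n$ such that
\[
|t_{i+1}-t_i-1|\le 1/2,\qquad |z_i-\phi^{t_i}(z)|\le R^{\kappa N+1}.
\]
If $n=\lfloor R^{-\kappa N-1}\rfloor$, then $\phi^t(z)$, $0\le t\le t_n$, runs at least $1/R$ times along a closed curve.
\end{lemma}

\begin{proof}
By \eqref{eq:approx}, $H(z_i)-H(z)=O(nR^M)=O(R^{2\kappa N+2})$. This gives the first assertion, and also $|z_i|\ge R^\kappa$. By (L2), $z_i$ is within $O(R^{\kappa N+2})$ of a point $w_i$ of the level set $\Lambda=\{H=H(z)\}$, and we take $w_0=z$. Then $w_{i+1}-\phi^1(w_i)=O(R^{\kappa N+2})$. The speed of the flow on $\Lambda$ is at least $cR^{\kappa N}$, so (L1) gives $w_{i+1}=\phi^{1+o(1)}(w_i)$. This defines the times $t_i$.

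For the last value of $n$, the trajectory covers a length at least $c/R$ inside $D_{2R}$. On the other hand, $\Lambda\cap D_{2R}$ has length $O(R)$ by Crofton's formula, since $H$ is a polynomial. The last assertion follows.
\end{proof}

\begin{lemma}\label{lem:centre}
If the origin is an isolated real zero of $H$, then $q$ is turning.
\end{lemma}

\begin{proof}
Following the descending gradient line of $|H|$ from $z$ for a length $|z|/2$, we see that $|H(z)|\ge c|z|^{N+1}$. Let $z\in C_r$, and put
\[
R=r^{1/(N+1)},\qquad \kappa=(N+1)(N+2),\qquad j=\lfloor R^{-\kappa N-1}\rfloor .
\]
Then $R^\kappa\le|H(z)|\le Cr^2$. As long as Lemma \ref{lem:follow} applies we have $|H(z_i)|\le Cr^2$, and so $|z_i|\le CR^2$. By induction, the lemma applies up to time $j$. The closed trajectory that it provides encloses a zero of $X_H$, hence the origin.

Let $\Delta_0$ be the determination with $|\Delta_0|<\pi/4$. The sum $\sum_{i<j}\Delta_0(z_i)$ differs by $o(1)$ from the change of $\arg\phi^t(z)$ on $[0,t_j]$. Each full turn contributes $2\pi$, always with the same sign. The incomplete turn contributes a bounded amount, because a line meets the closed trajectory in at most $M$ points. This proves \eqref{eq:turning} for $\Delta_0$ when $r$ is small. The other determinations have constant sign and modulus greater than $\pi$, so they also satisfy it.
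\end{proof}

From now on we assume that the origin is not an isolated zero. Near it, $\{H=0\}$ consists of the origin and finitely many analytic arcs, which we call \emph{rays}. Each ray is a trajectory of $X_H$, either incoming or outgoing. Since $H$ changes sign across each ray, the two kinds alternate. By (L1), two rays are at distance at least $c|z|^N$ near a point $z$ of one of them. We now construct a stable branch along each incoming ray. The outgoing ones are treated with $f^{-1}$.

\begin{lemma}\label{lem:curve}
For large $T$, the time parametrization $\gamma$ of an incoming ray extends holomorphically to $\Omega=\{|\arg(t-T)|<3\pi/4\}$, and there
\begin{equation}\label{eq:gamma}
c|t|^{-\nu}\le|\gamma(t)|^N\le C|t|^{-1},\qquad |H_y(\gamma(t))|\ge c|t|^{-\nu},
\end{equation}
in suitably rotated coordinates. There is a holomorphic map $\zeta:\Omega\to\C^2$, real for real $t$, with
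\[
f(\zeta(t))=\zeta(t+1),\qquad \zeta(t)=\gamma(t)+O(|t|^{-4\nu-4}).
\]
If an orbit satisfies $z_n=\gamma(n+t_*)+O(n^{-8\nu-7})$ with $t_*\in\R$, then $z_n=\zeta(n+t_*)$ for large $n$.
\end{lemma}

\begin{proof}
After a rotation, the ray is $s\mapsto(s^d,\psi(s))$, $s>0$, where $\psi(s)=o(s^d)$ is a convergent real power series. The integer $d$ is at most the order of $H$, so $d\le N+1$. Along the ray $H_x=o(H_y)$. Hence $H_y=-bs^{d+l}(1+O(s))$, with $b>0$ and $d+l\le dN$. Moreover $l\ge1$, because $DX_H(0)$ is nilpotent.

In the variable $w=d/(bls^l)$, the flow on the ray reads $\dot w=1+O(w^{-1/l})$. So a real solution extends to $\Omega$ with $w(t)\sim t$. Therefore $|\gamma|\asymp|t|^{-d/l}$, and $H_y(\gamma)$ is asymptotic to a non-zero multiple of $t^{-(d+l)/l}$. This gives \eqref{eq:gamma}.

A direct computation shows that the variational equation along $\gamma$ has the solutions
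\[
v_1=X_H(\gamma),\qquad v_2=a\,v_1+(0,1/H_y(\gamma)),\qquad\text{where }\ \dot a=H_{yy}(\gamma)/H_y(\gamma)^2 .
\]
We take $a$ real for real $t$. The matrix $Y=(v_1,v_2)$ has determinant $1$, and $\|Y^{\pm1}\|\le C|t|^P$ with $P=2\nu+1$. Writing $\zeta=\gamma+Yu$, the invariance equation becomes $u(t+1)=u(t)+E(t,u(t))$, where
\[
E(t,u)=Y(t+1)^{-1}\bigl[f(\gamma(t)+Y(t)u)-\gamma(t+1)\bigr]-u .
\]
Put $Q=3P+2$. We have $\phi^1(\gamma(t))=\gamma(t+1)$ and $D\phi^1(\gamma(t))Y(t)=Y(t+1)$. Hence, for $|u|\le2|t|^{-Q}$,
\[
|E(t,u)|\le C|t|^P\bigl(|t|^{-M/N}+|t|^{2P}|u|^2\bigr)\le C|t|^{-Q-2}.
\]
By Cauchy's estimate, $\|\partial_uE\|\le C|t|^{-2}$ for $|u|\le|t|^{-Q}$. On $\Omega$ we have $|t+n|\ge c(|t|+n)$ for $n\ge0$. So, for large $T$, the operator
\[
u\longmapsto-\sum_{n\ge0}E(t+n,u(t+n))
\]
is a contraction of the set of holomorphic functions with $\sup_\Omega|t|^Q|u(t)|\le1$. It preserves reality. Its fixed point gives $\zeta$, since $Q-P=4\nu+4$.

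For an orbit as in the statement, $u_n=Y(n+t_*)^{-1}(z_n-\gamma(n+t_*))$ is $O(n^{-Q-1})$ and satisfies the same recursion. The same contraction, acting on sequences, gives $u_n=u(n+t_*)$ for large $n$.
\end{proof}

We extend $\zeta$ to $\R$ by iterating $f^{-1}$. By \eqref{eq:gamma} and Cauchy's estimate, $\zeta'=\gamma'+o(|\gamma'|)$ as $t\to+\infty$. Hence $\zeta$ is a stable branch, and $|\zeta(t)|$ is eventually decreasing. Its distance to the ray is $o(|\zeta|^N)$, so these branches are locally disjoint and have the same cyclic order as the rays. This proves (S1).

\begin{lemma}\label{lem:isolation}
The branches constructed above satisfy {\rm(S2)}.
\end{lemma}

\begin{proof}
By (L2), a small point $z\neq0$ with $|H(z)|\le|z|^A$ is within $C|z|^{A-N}$ of a point $w$ of exactly one ray. We say that $z$ is in the \emph{horn} of that ray. Then
\begin{equation}\label{eq:horn}
f(z)=\phi^1(w)+O(|z|^{A-N}).
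\end{equation}
It follows that $f$ increases $|z|$ by at least $c|z|^N$ in an outgoing horn, and decreases it by at least that amount in an incoming one. It also follows that $f(z)$ cannot lie in another horn. In an outgoing horn
\[
|H(f(z))|\le|z|^A+C|z|^M\le|f(z)|^A ,
\]
so the orbit remains in the horn until it leaves $D$.

Next suppose that $z\ne0$ is in no horn, and put $R=3|H(z)|^{1/A}>3|z|$. Then $|H(z)|\ge R^{A+1}$. There are no small closed trajectories, because they would enclose a local extremum of $H$ and the only critical point is not one. By Lemma \ref{lem:follow}, with $\kappa=A+1$, the orbit leaves $D_R$ within the time allowed there. The last point $z_n$ before the exit has $|z_n|\ge8R/9$, so $|H(z_n)|\le\frac32|H(z)|\le|z_n|^A$. Since $|z_{n+1}|>|z_n|$, the point $z_n$ is in an outgoing horn. Thus the orbit leaves $D$ also in this case.

Consequently, a forward orbit $z_n\ne0$ that stays in $D$ stays in one incoming horn and tends to the origin. By \eqref{eq:gamma}, we can write $z_n=\gamma(t_n)+O(t_n^{-9\nu-8})$ with $t_n\to\infty$. From \eqref{eq:horn} and \eqref{eq:gamma} we get $t_{n+1}=t_n+1+O(t_n^{-8\nu-8})$. Therefore $t_n=n+t_*+O(n^{-8\nu-7})$ for some $t_*$. By Lemma \ref{lem:curve} the orbit lies on the branch $\zeta$. Since it stays in $D$, it lies on the local branch. Backward orbits are treated in the same way.
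\end{proof}

\begin{proof}[End of the proof of Theorem A]
Part (a) has been proved. For (b), note that an analytic chart of $S$ extends to a holomorphic chart of $X$. We claim that each branch lies in the image of an injective holomorphic map $\zeta:\C\to X$ with $F\circ\zeta=\zeta\circ\mathcal A$, where $\mathcal A$ is affine.

At a hyperbolic point this is Poincar\'e's parametrization: $\zeta(0)=q$, and $\mathcal A$ is multiplication by the eigenvalue. At a unipotent point, $\mathcal A(t)=t+1$, and we extend the map of Lemma \ref{lem:curve} by $\zeta(t)=F^{-n}(\zeta(t+n))$. To check injectivity, suppose that $\zeta(t)=\zeta(t')$, so that $\zeta(t+n)=\zeta(t'+n)$ for all $n$. The first coordinate of the difference is
\[
(t-t')H_y(\gamma(n))(1+o(1))+O(n^{-4\nu-4}),
\]
and \eqref{eq:gamma} forces $t=t'$. In this case $\zeta(t)\to q$ as $t\to\infty$ in the sector $|\arg t|\le2\pi/3$ if the branch is stable, and in the opposite sector if it is unstable.

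Suppose that an unstable branch of $p$ and a stable branch of $q$ share an arc. Let $\zeta^u,\mathcal A^u$ and $\zeta^s,\mathcal A^s$ be the associated maps. The analytic set
\[
Z=\{(t,t')\in\C^2\mid \zeta^u(t)=\zeta^s(t')\}
\]
has an irreducible component of dimension one. Both projections are injective on $Z$, so this component is the graph of an injective holomorphic function $\sigma$ on a domain $V\subset\C$.

The graph is closed, so $\sigma\to\infty$ at every finite boundary point of $V$. Near such a point, extend $1/\sigma$ by zero outside $V$. The extension is continuous and is holomorphic off its zero set, so it is holomorphic by Rad\'o's Theorem. Hence $\C\setminus V$ is discrete, and $\sigma$ is an injective meromorphic function on $\C$. That is, $\sigma$ is a M\"obius transformation.

Since $Z$ is invariant, $\sigma\circ\mathcal A^u=\mathcal A^s\circ\sigma$. If one of the affine maps is a dilation then so is the other, and $\sigma$ sends the attracting fixed point $\infty$ of $\mathcal A^u$ to $0$. So $\zeta^u(t)\to q$ as $t\to\infty$. If both are translations, then $\sigma$ is a translation. The two sectors of convergence overlap and cover a neighbourhood of infinity, so $p=q$ and again $\zeta^u(t)\to q$. In both cases $\zeta^u$ extends holomorphically to the Riemann sphere. Its image is an invariant rational curve, contrary to the hypothesis.
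\end{proof}

\section{Proof of Theorem B}\label{sec:B}

In this section $f$ has isolated periodic points and no connections, and so do its iterates. The proof has three parts. We show that every branch returns to its saddle, that any intersection of branches produces transversal homoclinic points, and that few saddles can have disjoint branches.

\subsection*{Recurrence of the branches}
This part follows the scheme of \cite{Mat81,OC22}, with Theorem A(a) in place of the non-degeneracy assumptions.

\begin{lemma}\label{lem:accum}
A branch $L$ of a generalized saddle $q$ that meets an invariant continuum $K$ is contained in $K$.
\end{lemma}

\begin{proof}
Otherwise, since $K$ meets every fundamental domain of $L$, some arc $\beta\subset L$ is a crosscut of a component $U$ of $S\setminus K$. Let $f^n(U)=U$. The forward or backward images $\beta_i$ of $\beta$ under $f^n$ are crosscuts of $U$ that converge to $q\in K$. For large $i$, the crosscut $\beta_i$ lies in an annular end and so divides $U$ into two parts. The areas of these parts are positive and do not depend on $i$. But any given compact connected subset of $U$ is eventually contained in one of them, so the smaller area tends to zero. This is a contradiction.
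\end{proof}

\begin{lemma}\label{lem:primeend}
Let $K$ be an invariant continuum, $U$ an invariant component of $S\setminus K$, and $e$ a prime end fixed by $\wh f$. Then there is a generalized saddle $q$ such that:
\begin{itemize}
\item[(a)] $e$ has neighbourhoods whose traces on $U$ lie in arbitrarily small discs about $q$;
\item[(b)] some sector of $q$ is disjoint from $K$ near $q$ and has a side contained in $K$.
\end{itemize}
\end{lemma}

\begin{proof}
We begin with an argument of Cartwright and Littlewood \cite{CL51}. Let the crosscut $\beta$ cut off the trace $W$ of a neighbourhood of $e$, with area less than half that of $U$. Then
\begin{equation}\label{eq:CL}
\beta\cap f^j(\beta)\ne\emptyset\qquad\text{for all } j\ge1 .
\end{equation}
Indeed, $W$ and $f^j(W)$ meet and do not cover $U$. If their boundaries in $U$ were disjoint, one would contain the closure in $U$ of the other, although they have the same area.

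By \eqref{eq:CL}, all principal points of $e$ are fixed. Since there are finitely many fixed points, (P2) shows that there is just one principal point $q$. Let $\Gamma$ and $\beta_r$ be as in (P3), and take $D$ so small that $K\not\subset D$. As $K$ is connected, a closed curve in $U\cap\inte D$ has winding number zero around every point of $K\cap D$.

\smallskip
\noindent{\it Step 1. The point $q$ is not turning.}
By the last observation, $\arg$ has a continuous determination $\theta$ on $U\cap\inte D$. Suppose that $q$ is turning, and take $r$ and $j$ as in \eqref{eq:turning}. By \eqref{eq:CL}, the set $\bigcup_{i<j}f^i(\beta_r)$ is connected. So $\theta\circ f-\theta$ coincides on it with one of the determinations $\Delta$. Again by \eqref{eq:CL}, there is $z\in\beta_r$ with $f^j(z)\in\beta_r$. As $\beta_r$ is an arc of a circle, $|\theta(f^j(z))-\theta(z)|\le2\pi$. This contradicts \eqref{eq:turning}.

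\smallskip
By Theorem A(a), $q$ is a generalized saddle. By Lemma \ref{lem:accum}, each of its branches is contained in $K$ or disjoint from $K$. Remove from $D\setminus\{q\}$ the local branches of the first kind, and let $\Phi$ be the component of what remains that contains the final part of $\Gamma$.

\smallskip
\noindent{\it Step 2. The set $\Phi$ is disjoint from $K$ near $q$.}
If $\Phi$ contains a local branch, then each of its sectors has a side that meets $K$ only at $q$, and Lemma \ref{lem:passage} applies. Otherwise $\Phi$ is a sector whose sides $B^s,B^u$ lie in $K$. Shrinking $D$ and discarding a piece of $\Gamma$, we may assume that $\Gamma$ starts on $\partial D$ and then lies in $\Phi\cap\inte D$. It divides $\Phi$ into a part $\Phi^-$ adjacent to $B^s$ and a part $\Phi^+$ adjacent to $B^u$.

Suppose that $K\cap\Phi$ has points arbitrarily near $q$. Their passages avoid $\Gamma$. By Lemma \ref{lem:passage} they begin in $\Phi^-$ and end in $\Phi^+$. So each contains a point
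\[
y\in K\cap\Phi^+\qquad\text{with}\qquad f^{-1}(y)\in\Phi^- .
\]
A limit of such points $y$ lies in $B^u$ and has its preimage in $B^s$. Hence they converge to $q$.

For each small radius $r$ in (P3), choose $s_r$ with $\Gamma(s_r)\in\beta_r$. By \eqref{eq:CL}, there is a path $\delta_r\subset\beta_r\cup f(\beta_r)$ from $\Gamma(s_r)$ to $f(\Gamma(s_r))$. Fix $r$. Choose $y$ so close to $q$ that $\delta_r$, $\Gamma[0,s_r]$ and $f(\Gamma[0,s_r])$ lie outside $D_{|y|}$. Then choose $r'$ so small that $\delta_{r'}$, $\Gamma[s_{r'},\infty)$ and $f(\Gamma[s_{r'},\infty))$ lie inside that disc. Consider the closed curve
\[
\Lambda=\Gamma[s_r,s_{r'}]\cup\delta_{r'}\cup f(\Gamma[s_r,s_{r'}])\cup\delta_r\subset U\cap\inte D .
\]

Let $\omega$ be the arc of $C_{|y|}$ that goes from $y$ to $B^s$ through $\Phi$. Modulo $2$, its intersection number with $\Gamma$ is $1$, since $y\in\Phi^+$. Its intersection number with $f(\Gamma)$ equals that of $f^{-1}(\omega)$ with $\Gamma$, which is $0$, since $f^{-1}(y)\in\Phi^-$. So $\omega$ has odd intersection number with $\Lambda$. But both endpoints of $\omega$ are in $K$, and $\Lambda$ has winding number zero around them. This contradiction completes Step 2.

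\smallskip
As $q$ is not isolated in $K$, the set $\Phi$ is not the whole punctured disc. This gives (b). For small $r$, the arc $\Phi\cap C_r$ is a crosscut of $U$, and it is the only one in $C_r$ that meets $\Gamma$. Hence it is $\beta_r$, and it cuts off $\Phi\cap\inte D_r$. This gives (a).
\end{proof}

\begin{lemma}\label{lem:noside}
If an invariant continuum $K$ contains a side of a sector $\Sigma$ of a generalized saddle $p$, then $K$ meets $\Sigma$ arbitrarily near $p$.
\end{lemma}

\begin{proof}
Suppose not, and let $L\subset K$ be the branch of that side, say unstable. Near $p$, the sector lies in a component $U$ of $S\setminus K$, which is invariant. For very negative $t$, the small half-discs of $\Sigma$ centred at $L(t)$ define a prime end $\wh L(t)$. Using $\wh f(\wh L(t))=\wh L(t+1)$, we extend $\wh L$ to a continuous injective map $\R\to\partial\wh U$. As $t\to+\infty$, it converges to a fixed prime end $e$.

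The point $L(t)$ is in the closure of the trace of every neighbourhood of $\wh L(t)$. So Lemma \ref{lem:primeend}(a) shows that $L(t)$ tends to a generalized saddle $q$. By (S2), a tail of $L$ lies in a stable branch of $q$. This is a connection.
\end{proof}

\begin{proposition}\label{prop:closure}
All tails of all branches of a generalized saddle $p$ have the same closure $K(p)$, which meets every sector of $p$ arbitrarily near $p$. An invariant continuum that contains $p$ contains $K(p)$.
\end{proposition}

\begin{proof}
Let $L$ and $L'$ be the branches that bound a sector. By Lemma \ref{lem:noside}, $\overline L$ meets this sector arbitrarily near $p$. By Lemmas \ref{lem:passage} and \ref{lem:accum}, $L'\subset\overline L$. By symmetry, all branches have the same closure $K(p)$.

The intersection $\omega(L)$ of the closures of the tails of $L$ is compact, connected and invariant, and $\overline L=\{p\}\cup L\cup\omega(L)$. Since $L\cap L'$ is countable, $\omega(L)$ is a continuum that meets $L'$. So it contains $\overline{L'}=K(p)$.

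Finally, an invariant continuum through $p$ meets a branch by Lemma \ref{lem:passage}, and contains it by Lemma \ref{lem:accum}.
\end{proof}

\subsection*{From an intersection to a transversal homoclinic point}
In the next two lemmas, $p$ is a hyperbolic fixed point with positive eigenvalues.

\begin{lemma}\label{lem:cross}
If an unstable branch $L^u$ of $p$ meets a stable branch $L'$ of any generalized saddle $q$, then $L^u$ crosses both stable branches of $p$. The same holds with the words stable and unstable interchanged.
\end{lemma}

\begin{proof}
Let $z\in L^u\cap L'$ and $n>2g$. Let $G$ be the union of the arcs of $L^u$ and of $L'$ that join $z$ to $f^n(z)$. These arcs meet in a finite set with at least $n+1$ points. So $G$ is a graph whose first Betti number exceeds $2g$, and $S\setminus G$ is disconnected. By Lemma \ref{lem:accum}, $G\subset K(p)$.

Suppose that a stable branch of $p$ does not cross $L^u$, and take a tail of it that avoids the arc $L'[z,f^n(z)]$. This tail can touch $G$ only at interior points of edges, and without changing sides. Hence it lies in the closure of one component of $S\setminus G$. By Proposition \ref{prop:closure}, so does $K(p)$.

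Any other component $W$ is then disjoint from $K(p)$ and has its boundary in $G\subset K(p)$. It is therefore a component of $S\setminus K(p)$, and it is periodic. So $\partial W$ is a non-empty compact subset of $G$, invariant under an iterate. This is impossible, because every point of $G$ tends to $p$ in the past or to $q$ in the future, and $p,q\notin G$.
\end{proof}

The following lemma is the argument of \cite{CR80} and \cite[Section 4]{FGJ24}, in the coordinates \eqref{eq:moser}.

\begin{lemma}\label{lem:transversal}
If branches $L^u$ and $L^s$ of $p$ cross, then they meet transversally at some point.
\end{lemma}

\begin{proof}
Take the sector between them to be the first quadrant. The orbit of the crossing contains points $(0,\eta_0)$ and $(\xi_0,0)$ of the chart, with $\xi_0,\eta_0>0$. Since the branches cross, $L^u$ contains an analytic arc $\gamma_1$ that enters the quadrant from $(0,\eta_0)$, and $L^s$ contains an arc $\gamma_2$ that enters it from $(\xi_0,0)$.

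The contacts have finite order, so both arcs can be parametrized by $s=\xi\eta$. We write $\gamma_j(s)=(\xi_j(s),\eta_j(s))$, where the components are convergent series in a fractional power of $s$. Put
\[
\tau(s)=\frac{\log(\xi_2(s)/\xi_1(s))}{\log\lambda(s)}=\frac{\log(\xi_2(s)\eta_1(s))-\log s}{\log\lambda(s)} .
\]
As $s\to0^+$ we have $\tau(s)\to\infty$ and $s\tau'(s)\to-1/\log\lambda(0)$. So for every large integer $n$ there is $s_n$ with $\tau(s_n)=n$ and $\tau'(s_n)\ne0$. Near $s_n$, the curves $f^n(\gamma_1)$ and $\gamma_2$ are graphs over $s$ in the coordinates $(s,\log\xi)$. Their difference is $(n-\tau(s))\log\lambda(s)$, which has a simple zero at $s_n$.
\end{proof}

\subsection*{Saddles with disjoint branches}
Let $\mathcal P$ be a non-empty finite set of hyperbolic fixed points with positive eigenvalues, whose branches are pairwise disjoint. We prove that $\#\mathcal P\le2g-2$. We use the first entry argument of \cite{Oli87}, together with a count modelled on the decomposition of a minimal flow into rectangles over a transversal.

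Fix disjoint charts \eqref{eq:moser} at the points of $\mathcal P$, and a small $\rho>0$. For a sector $\Sigma$, taken as the first quadrant, let
\[
R_\eps(\Sigma)=\{0<\xi\le\rho,\ 0<\eta\le\rho,\ \xi\eta\le\eps\}.
\]
The part of its boundary off the axes is an arc $J$, going from $(\rho,0)$ to $(0,\rho)$, which meets each half-line of the quadrant issuing from the origin once. The points of $J$ whose image is not in $R_\eps(\Sigma)$ form an initial subarc $J^+$. Those whose preimage is not in $R_\eps(\Sigma)$ form a final subarc $J^-$. We fix $\eps_0$ such that $J^+$ and $J^-$ are disjoint for all $\eps\le\eps_0$.

Let $p$ be the vertex of $\Sigma$, and let $L$ be a branch of a point $p'\in\mathcal P$ with $K(p')=K(p)$. By Proposition \ref{prop:closure}, $L$ meets $R_\eps(\Sigma)$. It has a first point $z$ there, because it can meet the sides of $\Sigma$ only along its own initial segment. If $L$ is unstable, then $f^{-1}(z)$ comes earlier on $L$, and so $z\in J^-$. If $L$ is stable, then $z\in J^+$. We define the \emph{edge} of $L$ as the arc of $L$ from $p'$ to $z$, followed by the straight segment from $z$ to $p$.

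\begin{lemma}\label{lem:loops}
The edges of the two branches that bound $\Sigma$ are non-contractible closed curves.
\end{lemma}

\begin{proof}
They are simple closed curves that meet only at $p$. Around $p$ we find, in this order, the unstable side, the segment of the stable edge, the segment of the unstable edge, and the stable side. So their intersection number is odd.
\end{proof}

\begin{proposition}\label{prop:count}
We have $\#\mathcal P\le2g-2$.
\end{proposition}

\begin{proof}
Divide $\mathcal P$ into classes $\mathcal P_1,\mathcal P_2,\dots$ according to the continua $K(p)$, which we call $K_1,K_2,\dots$. Number them so that $K_j\not\subset K_i$ for $j<i$. Choose a point $p_j\in\mathcal P_j$ and a sector $\Sigma_j$ of it. Given $\eps_j$, let $G_j$ be the graph formed by the edges, relative to $R_{\eps_j}(\Sigma_j)$, of all the branches of the points of $\mathcal P_j$.

We choose $\eps_1,\eps_2,\dots$ in this order, so small that:
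\begin{itemize}
\item[(i)] $R_{\eps_j}(\Sigma_j)$ avoids $G_i$ for $i<j$, and avoids $K_i$ for $i>j$;
\item[(ii)] $G_j$ meets $R_{\eps_0}(\Sigma')$ for every sector $\Sigma'\ne\Sigma_j$ of a point of $\mathcal P_j$.
\end{itemize}
For (i), note that the sides of $\Sigma_j$ avoid the earlier graphs. They also avoid $K_i$ for $i>j$, since otherwise $p_j\in K_i$ and $K_j\subset K_i$ by Proposition \ref{prop:closure}. For (ii), note that the edges exhaust the branches as $\eps_j\to0$.

By (i), the graphs $G_j$ are disjoint. Their union $G$ is an embedded graph with $n=\#\mathcal P$ vertices and $4n$ edges. Orient the edges in the direction of the dynamics. Thus an unstable edge leaves its saddle and ends with a segment, while a stable edge starts with a segment and arrives at its saddle. Call an angle between two consecutive edges at a vertex a \emph{source} if both edges leave the vertex, a \emph{sink} if both arrive, and \emph{mixed} otherwise.

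The sectors other than the $\Sigma_j$ are mixed angles. Let $n_j=\#\mathcal P_j$. Going through $\Sigma_j$ we find its unstable side, then $2n_j$ leaving segments, then $2n_j$ arriving segments, and finally its stable side. So $\Sigma_j$ contains $2n_j$ sources, $2n_j$ sinks, and one mixed angle, which we call the \emph{middle} angle. In total there are $2n$ sources.

We claim that every component $\mathcal F$ of $S\setminus G$ which is a disc has a source on its boundary. Suppose not. Sources and sinks alternate along the boundary, so all the angles of $\mathcal F$ are mixed, and its boundary is an oriented cycle in some $G_j$. In this cycle an unstable edge must be followed by the middle angle and then by a stable edge. A stable edge must be followed by a sector and then by an unstable edge. The middle angle occurs only once. Therefore the boundary consists of exactly two edges, those of the branches that bound a sector $\Sigma'\ne\Sigma_j$.

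By (ii), the compact set $G\cap R_{\eps_0}(\Sigma')$ is not empty. Let $\eps'>0$ be the minimum of $\xi\eta$ on it. The part of $R_{\eps'}(\Sigma')$ where $\xi\eta<\eps'$ is connected and avoids $G$, so it lies in $\mathcal F$. A point where the minimum is attained then lies on $\partial\mathcal F$, hence on the edge of one of the two branches that bound $\Sigma'$.

Consider the edge of that branch relative to $R_{\eps'}(\Sigma')$. It starts at the angle $\Sigma'$, runs along an arc of $\partial\mathcal F$, and returns to the same angle through $\mathcal F$. Since $\mathcal F$ is a disc, in whose boundary that arc occurs only once, this closed curve is contractible. This contradicts Lemma \ref{lem:loops} and proves the claim.

Thus at most $2n$ components of $S\setminus G$ are discs. The others have non-positive Euler characteristic. Hence
\[
2-2g=\chi(G)+\sum_{\mathcal F}\chi(\mathcal F)\le(n-4n)+2n=-n .\qedhere
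\]
\end{proof}

\begin{proof}[End of the proof of Theorem B]
(a) Let $\mathcal P$ be a non-empty finite set of exceptional hyperbolic periodic points. Passing to an iterate, we assume that they are fixed and have positive eigenvalues. Suppose that a branch of some $p\in\mathcal P$ meets a branch of the opposite type. Applying Lemma \ref{lem:cross} twice, each unstable branch of $p$ crosses each stable branch of $p$. By Lemma \ref{lem:transversal}, $p$ is then not exceptional. Hence all the branches of the points of $\mathcal P$ are pairwise disjoint, and Proposition \ref{prop:count} gives $\#\mathcal P\le2g-2$.

(b) A periodic prime end is fixed by an iterate. For that iterate, Lemma \ref{lem:primeend}(b) contradicts Lemma \ref{lem:noside}. Finally, a point of a simple closed curve determines exactly two prime ends of the complement, one on each side. If the curve is invariant under an iterate and the point is periodic, these prime ends are periodic.
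\end{proof}

\section{Proof of Theorem C}\label{sec:C}

Let $w$ be a non-constant real trigonometric polynomial, and let
\[
f(x,y)=(x+y+w(x),\ y+w(x)).
\]
This formula defines an automorphism of $X=(\C/2\pi\Z)^2\cong(\C^*)^2$, which contains $\T^2$ as a totally real submanifold. There are no compact curves in $X$. So only one hypothesis of Theorem A remains to be checked.

\begin{lemma}\label{lem:isolated}
The map $f$ has isolated periodic points.
\end{lemma}

\begin{proof}
The orbits of the lift of $f$ to $\R^2$ satisfy $y_j=x_j-x_{j-1}$ and $x_{j+1}-2x_j+x_{j-1}=w(x_j)$. A fixed point of $f^n$ has a lift in $[0,2\pi]^2$ such that $(x_n,y_n)=(x_0,y_0)+2\pi(a,b)$, where $(a,b)$ belongs to a finite subset of $\Z^2$. Fix $(a,b)$. The point is determined by $\mathbf x=(x_0,\dots,x_{n-1})$, which lies in a bounded set and solves a system
\[
w(x_j)=\ell_j(\mathbf x),\qquad 0\le j<n,
\]
with affine functions $\ell_j$. It is enough to show that the set $Z\subset\C^n$ of complex solutions is discrete.

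We have $|w(x)|\ge ce^{|\operatorname{Im}x|}$ for large $|\operatorname{Im}x|$. Hence $|\operatorname{Im}\mathbf x|\le C\log(2+|\mathbf x|)$ on $Z$, and
\[
\operatorname{Re}\sum_jx_j^2=|\mathbf x|^2-2|\operatorname{Im}\mathbf x|^2\longrightarrow+\infty\qquad\text{as }\mathbf x\to\infty\text{ in }Z .
\]
This pluriharmonic function attains its minimum on each irreducible component of $Z$, so it is constant there. Thus each component is a compact analytic subset of $\C^n$, that is, a point.
\end{proof}

\begin{proof}[Proof of Theorem C]
By Lemma \ref{lem:isolated} and Theorem A, $f$ has no connections. Theorem B, with $g=1$, gives the transversal homoclinic points, and the Birkhoff--Smale Theorem gives the Cantor set. This proves (a).

The first assertion of (b) follows from Theorem B(b). By Birkhoff's Theorem, a rotational invariant circle of the map on the cylinder is a graph over the $x$ variable, so it projects to an invariant simple closed curve of $\T^2$. If its rotation number were rational, it would contain a periodic point.
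\end{proof}

\begin{remark}
Theorems A and B also apply to a real automorphism of a real K3 surface with no periodic curves. Its iterates have finitely many fixed points, and each component of the real locus carries an area form preserved by an iterate. So, on a component of genus $g$, all saddles but at most $\max\{0,2g-2\}$ have transversal homoclinic points. The theorems apply as well to pseudo-Anosov classes acting on the spheres of irreducible $SU(2)$ characters of the once-punctured torus with fixed boundary trace, since the ambient cubic surfaces contain no periodic curves \cite{Can09}. There no saddle is exceptional.
\end{remark}

\begin{remark}
The homoclinic points of Theorem C are points of the torus; we do not claim that their lifts to the cylinder are homoclinic. Also, for $g\ge2$, Theorem B(a) bounds the number of exceptional saddles, but we have not shown that they disappear when there are more than $2g-2$ saddles, as they do under the generic hypotheses of Theorem \ref{thm:LS}.
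\end{remark}

\begin{thebibliography}{CGPT25}

\bibitem[Can09]{Can09} S. Cantat. Bers and H\'enon, Painlev\'e and Schr\"odinger. \emph{Duke Math. J.}, 149:411--460, 2009.

\bibitem[CGPT25]{CGPT25} M. J. Capi\'nski, M. Gr\"oger, A. Passeggi, and F. A. Tal. Conditions implying annular chaos: quantitative results and computer assisted proofs. arXiv:2506.06608, 2025.

\bibitem[CL51]{CL51} M. L. Cartwright and J. E. Littlewood. Some fixed point theorems. \emph{Ann. of Math.}, 54:1--37, 1951.

\bibitem[CR80]{CR80} R. C. Churchill and D. L. Rod. Pathology in dynamical systems III. Analytic Hamiltonians. \emph{J. Differential Equations}, 37:23--38, 1980.

\bibitem[DRR81]{DRR81} F. Dumortier, P. R. Rodrigues, and R. Roussarie. \emph{Germs of diffeomorphisms in the plane}. Lecture Notes in Math. 902, Springer, 1981.

\bibitem[FGJ24]{FGJ24} E. Fontich, A. Garijo, and X. Jarque. Chaotic dynamics at the boundary of a basin of attraction via non-transversal intersections for a non-global smooth diffeomorphism. arXiv:2405.08812, 2024.

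\bibitem[Fon90]{Fon90} E. Fontich. Transversal homoclinic points of a class of conservative diffeomorphisms. \emph{J. Differential Equations}, 87:1--27, 1990.

\bibitem[Gel99]{Gel99} V. G. Gelfreich. A proof of the exponentially small transversality of the separatrices for the standard map. \emph{Comm. Math. Phys.}, 201:155--216, 1999.

\bibitem[Hak98]{Hak98} M. Hakim. Analytic transformations of $(\C^p,0)$ tangent to the identity. \emph{Duke Math. J.}, 92:403--428, 1998.

\bibitem[LS22]{LS22} P. Le Calvez and M. Sambarino. Homoclinic orbits for area preserving diffeomorphisms of surfaces. \emph{Ergodic Theory Dynam. Systems}, 42:1122--1165, 2022.

\bibitem[Mat81]{Mat81} J. N. Mather. Invariant subsets for area preserving homeomorphisms of surfaces. In \emph{Mathematical Analysis and Applications, Part B}, pages 531--562. Academic Press, 1981.

\bibitem[Mat82]{Mat82} J. N. Mather. Topological proofs of some purely topological consequences of Carath\'eodory's theory of prime ends. In \emph{Selected Studies}, pages 225--255. North-Holland, 1982.

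\bibitem[McG73]{McG73} R. McGehee. A stable manifold theorem for degenerate fixed points with applications to celestial mechanics. \emph{J. Differential Equations}, 14:70--88, 1973.

\bibitem[Mos56]{Mos56} J. Moser. The analytic invariants of an area-preserving mapping near a hyperbolic fixed point. \emph{Comm. Pure Appl. Math.}, 9:673--692, 1956.

\bibitem[Mos73]{Mos73} J. Moser. \emph{Stable and random motions in dynamical systems}. Princeton University Press, 1973.

\bibitem[OC22]{OC22} F. Oliveira and G. Contreras. No elliptic points from fixed prime ends. arXiv:2205.14768, 2022.

\bibitem[Oli87]{Oli87} F. Oliveira. On the generic existence of homoclinic points. \emph{Ergodic Theory Dynam. Systems}, 7:567--595, 1987.

\bibitem[Oli24]{Oli24} F. Oliveira. Positive topological entropy for the standard map. arXiv:2404.02209, 2024.

\bibitem[Pix82]{Pix82} D. Pixton. Planar homoclinic points. \emph{J. Differential Equations}, 44:365--382, 1982.

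\bibitem[Rob73]{Rob73} C. Robinson. Closing stable and unstable manifolds on the two sphere. \emph{Proc. Amer. Math. Soc.}, 41:299--303, 1973.

\bibitem[Sim82]{Sim82} C. Sim\'o. Stability of degenerate fixed points of analytic area preserving mappings. \emph{Ast\'erisque}, 98--99:184--194, 1982.

\bibitem[Tak72]{Tak72} F. Takens. Homoclinic points in conservative systems. \emph{Invent. Math.}, 18:267--292, 1972.

\bibitem[Ush80]{Ush80} S. Ushiki. Sur les liaisons-cols des syst\`emes dynamiques analytiques. \emph{C. R. Acad. Sci. Paris S\'er. A}, 291:447--449, 1980.

\end{thebibliography}

\end{document}
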